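\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Well-posedness for the dynamical sinh-Gordon and Toda equations
up to the critical charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove global existence and path-by-path uniqueness for the stochastic
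quantization equation
$d\Phi+(m^2-\Delta)\Phi\,dt+\int\alpha\,{:}e^{\alpha\cdot\Phi}{:}\,
\Lambda(d\alpha)\,dt=\sqrt{4\pi}\,dW$
on the two-dimensional torus, for almost every initial datum with respect to the
free field. The field may be vector-valued, and the charges $\alpha$ may point in
any direction and have any length $|\alpha|\le2$. This covers the Liouville,
sinh-Gordon and Toda interactions in the whole $L^1$ regime and at the critical
point. We also show that the usual regularized equations converge to the
solution, and that the Gibbs measure is reversible with a spectral gap. The proof
relies on monotonicity, on uniform integrability of the drift, and on the
convergence of Gaussian multiplicative chaos in a norm adapted to capacity.
\end{abstract}

\section{Introduction}

The subject of this paper is the singular stochastic partial differential equation
\begin{equation}\label{eq}
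 d\Phi_t+(m^2-\Delta)\Phi_t\,dt
 +\int_{\R^n}\alpha\,{:}e^{\alpha\cdot\Phi_t}{:}\,\Lambda(d\alpha)\,dt
 =\sqrt{4\pi}\,dW_t\qquad\text{in }\T\times(0,T)\,.
\end{equation}
Here $\Phi$ has $n$ components, $m>0$, $W$ is a cylindrical Wiener process on
$L^2(\T;\R^n)$, $\Lambda$ is a finite positive measure on the set of
\emph{charges} $\alpha$, and the colons denote renormalization. Equation
\eqref{eq} is the Langevin dynamics of the Euclidean field theories with
exponential interaction \cite{AHK}. We establish its global well-posedness for
charges of length $|\alpha|\le2$.

The solution of \eqref{eq} is a logarithmically correlated distribution, and each
renormalized exponential is a singular random measure, a Gaussian multiplicative
chaos. The ranges $|\alpha|<\sqrt2$ and $|\alpha|<2$ are known as the $L^2$ regime
and the $L^1$ regime; in the normalization of \cite{HKK2} the squares of these
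thresholds become $4\pi$ and $8\pi$. The value $|\alpha|=2$ is critical. There the
chaos requires an additional renormalization and has infinite expectation, and
beyond it the Wick exponential vanishes. Several well-known models are contained in
\eqref{eq}, and we now review what is known about them.

If $n=1$ and $\Lambda$ is a point mass at $\gamma>0$, we obtain the Liouville, or
$\exp(\Phi)_2$, equation. Weak solutions in the $L^2$ regime go back to Albeverio
and R\"ockner \cite{AR}. Garban \cite{Gar} started the pathwise theory, for small
$\gamma$. Global well-posedness was proved for $\gamma<\sqrt2$ by Hoshino, Kawabi
and Kusuoka \cite{HKK1} and by Oh, Robert and Wang \cite{ORW}, and then for
$\gamma<2$ in \cite{HKK2}. These global results subtract the linear solution, as
in \cite{DPD}, and use that the nonlinearity has a sign. The remainder is then
bounded above, so that its exponential is bounded. The critical value $\gamma=2$
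is not covered.

If $n=1$ and $\Lambda$ charges both $\gamma$ and $-\gamma$, we obtain the
sinh-Gordon equation, in which the nonlinearity has no sign. Contraction arguments
that do not use a sign give local solutions for $\gamma<2\sqrt2-2$
\cite{Gar,ORW}. Kusuoka and Nagoji \cite{KN} proved global well-posedness for
scalar equations with charges of both signs in the $L^2$ regime, and Barashkov and
De Vecchi \cite{BDV} treated an elliptic version in the same regime. To our
knowledge, the range $\sqrt2\le\gamma\le2$ has remained open.

If $n\ge2$ and $\Lambda$ is carried by a multiple of the simple roots of a Lie
algebra, possibly together with the lowest root, we obtain the conformal and affine
Toda interactions (see \cite{CRV} for the conformal theories). These are systems,
and no scalar comparison principle is available for them.

Our results cover all these cases at once. As far as we know, they are new for the
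sinh-Gordon equation when $\gamma\ge\sqrt2$, for the Toda systems, and, at the
critical charge, already for the Liouville equation. We work on the torus and with
a positive mass; the massless and the infinite-volume problems are not considered.

The approach is borrowed from the work of Scarpa \cite{Sca} on monotone stochastic
equations with no growth assumption, which builds on \cite{BDR,MS}. The idea there
is to control the drift in $L^1$ only, and to let uniform integrability take the
place of growth conditions. The chain rule needed to exploit monotonicity is
obtained by applying a positivity preserving smoothing operator to the equation,
and by removing it with Vitali's theorem. In our setting the drift is a measure,
and it is not a pointwise function of the solution, so two changes are needed.
First, we test with a bounded radial function, as in Kato's inequality and in the
$L^1$ theory of \cite{BS}. This preserves monotonicity for all charges
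simultaneously. Secondly, we measure the commutator between smoothing and
renormalized exponentiation in the norm dual to $L^\infty\cap H^1$, and we prove
that it tends to zero up to and including the critical charge. Uniform
integrability comes from the Gibbs measures of the regularized equations, a
classical source of estimates in this subject \cite{AR,DPD,HKK2}. The chaos of the
linear solution is never integrated in time, which is what allows us to reach
$|\alpha|=2$.

The paper is organized as follows. Section~\ref{results} contains the setting, the
notion of solution and the four main theorems. In Section~\ref{exist} we construct
the solution as the limit of a family of gradient dynamics. Section~\ref{dep} deals
with continuous dependence and uniqueness, Section~\ref{smooth} with the
approximation by smooth noise, and Section~\ref{gibbs} with the Gibbs measure. The
two tools used throughout are proved at the end: a deterministic stability
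inequality in Appendix~\ref{appA}, and the convergence of the chaos in
Appendix~\ref{appB}.

\section{Setting and main results}\label{results}

We fix $T>0$, $m>0$, $n\ge1$, and a filtered probability space
$(\Omega,\mathcal F,(\mathcal F_t),\PP)$ which satisfies the usual conditions and
carries the cylindrical Wiener process $W$. We set
\[
 \T:=(\R/2\pi\mathbb Z)^2\,,\qquad \cH:=H^{-2}(\T;\R^n)\,,\qquad
 A:=m^2-\Delta\,,\qquad S_t:=e^{-tA}\,,
\]
and write $\|\cdot\|_p$ for the norm of $L^p(\T)$. Finite $\R^n$-valued measures
embed continuously in $\cH$. The stochastic convolution
$W_A(t):=\sqrt{4\pi}\int_0^tS_{t-s}\,dW_s$ has continuous paths in $\cH$. The free
field $\mu$ is the centered Gaussian measure on $\cH$ with independent components
of covariance $2\pi A^{-1}$. Our only assumption on the interaction is
\begin{equation}\label{hyp}
 \begin{gathered}
 \Lambda\text{ is a finite positive measure on }\{\alpha\in\R^n:0<|\alpha|\le2\}\,,\\
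 \text{whose restriction to }\{|\alpha|=2\}\text{ has finite support.}
 \end{gathered}
\end{equation}

Let $\rho\in C_c^\infty(\R^2)$ be even, nonnegative, supported in the unit ball and
of integral one. For $\eps\in(0,1/3)$ put $\rho_\eps:=\eps^{-2}\rho(\cdot/\eps)$,
and let $c_\eps$ be the variance under $\mu$ of a component of $\rho_\eps*\phi(x)$.
For $\phi\in\cH$ we define
\begin{equation}\label{chaos}
 M^\eps_\alpha(\phi):=a_{\alpha,\eps}
 \exp\Big(\alpha\cdot(\rho_\eps*\phi)-\frac{|\alpha|^2}{2}c_\eps\Big)\,,\qquad
 a_{\alpha,\eps}:=\begin{cases}1&\text{if }|\alpha|<2\,,\\
 \sqrt{\log(1/\eps)}&\text{if }|\alpha|=2\,,\end{cases}
\end{equation}
and we identify this function with the measure of which it is the density.

Under $\mu$, the field $\alpha\cdot\phi/|\alpha|$ has covariance $-\log|x-y|$ plus
a continuous function which is locally of class $H^s$ for every $s<3$. For such
fields the following is known. As $\eps\searrow0$, the measures $M_\alpha^\eps$
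converge weakly, in $\mu$-probability, to a finite nonzero measure $M_\alpha$ that
does not depend on $\rho$; if $|\alpha|<2$, the total masses converge in
$L^1(\mu)$. See \cite{Ber} for $|\alpha|<2$, and \cite{JSW,Lac}, which extend
\cite{DRSV2}, for $|\alpha|=2$. Since the convergence then also holds in
$\Lambda\otimes\mu$-measure, we may fix a version of the limit $M_\alpha(\phi)$
which is Borel in $(\alpha,\phi)$. This is the meaning of
${:}e^{\alpha\cdot\phi}{:}$ in \eqref{eq}.

For a finite signed measure $\sigma$ on $\T$ we introduce the norm
\[
 \|\sigma\|_*:=\sup\Big\{\int_{\T}w\,d\sigma:\ w\in C^1(\T)\,,\
 \|w\|_\infty\le1\,,\ \|\nabla w\|_2\le1\Big\}\,.
\]
It is modelled on the space $L^1+H^{-1}$, which is the natural one for measures
that vanish on sets of zero capacity \cite{BGO}. It is bounded by the total
variation, and it equals the total mass if $\sigma\ge0$. It is lower semicontinuous
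under weak convergence, and it does not increase under convolution with
$\rho_\eps$. By a \emph{family} we mean a collection $N=(N_\alpha)$ of such
measures, measurable in $\alpha$, with $\Lambda$-integrable total variation. We set
\[
 \tn{N}:=\int\|N_\alpha\|_*\,\Lambda(d\alpha)\,,\qquad
 \Gamma N:=\int\alpha\,N_\alpha\,\Lambda(d\alpha)\,.
\]
Then $\|\Gamma N\|_\cH\le C\tn N$, and for $w\in C^1(\T;\R^n)$ with $|w|\le1$ we have
\begin{equation}\label{dual}
 \Big|\int_{\T}w\cdot\Gamma N\Big|\le2\tn N\,(1+\|\nabla w\|_2)\,,\qquad\quad
 \Big|\int_{\T}w\cdot\Gamma N\Big|\le2\tn N\quad\text{if }N\ge0\,.
\end{equation}
Finally, we write $M^\eps(\phi)$ and $M(\phi)$ for the families
$(M^\eps_\alpha(\phi))$ and $(M_\alpha(\phi))$, and we define
\begin{gather*}
 U^\eps(\phi):=\tn{M^\eps(\phi)}\,,\qquad U(\phi):=\tn{M(\phi)}\,,\\
 R_\eps(\phi):=\tn{M^\eps(\phi)-M(\phi)}+\tn{\rho_\eps*M(\phi)-M(\phi)}\,.
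\end{gather*}
The next proposition, proved in Appendix~\ref{appB}, is the only property of the
chaos on which the analysis of the equation depends.

\begin{prop}\label{P}
We have $U<\infty$ $\mu$-almost everywhere, and $R_\eps\to0$ in $\mu$-probability
as $\eps\searrow0$.
\end{prop}

We can therefore fix a sequence $\delta_j\searrow0$ such that the Borel set
\[
 \cG:=\{\phi\in\cH:\ U(\phi)<\infty\,,\ R_{\delta_j}(\phi)\to0\}
\]
has full $\mu$-measure. It is the set of fields whose exponentials are well defined.

\begin{dfn}\label{sol}
A \emph{solution} of \eqref{eq} is a process $\Phi$ with paths in $C([0,T];\cH)$
such that, almost surely, $\Phi_t\in\cG$ for almost every $t$,
$\int_0^TU(\Phi_t)\,dt<\infty$, and
\begin{equation}\label{mild}
 \Phi_t=S_t\Phi_0-\int_0^tS_{t-s}\,\Gamma M(\Phi_s)\,ds+W_A(t)
 \qquad\text{for every }t\in[0,T]\,.
\end{equation}
\end{dfn}

We call an initial datum $\Phi_0$ \emph{admissible} if it is
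$\mathcal F_0$-measurable and its law is absolutely continuous with respect to
$\mu$. The four main results follow; hypothesis \eqref{hyp} is in force in all of
them.

\begin{thm}\label{th1}
For every admissible $\Phi_0$ there exists an adapted solution $\Phi$ of
\eqref{eq}. For every $t$, the law of $\Phi_t$ is absolutely continuous with
respect to $\mu$. Moreover, for $\mu$-almost every $\phi\in\cH$ there exists an
adapted solution with $\Phi_0=\phi$.
\end{thm}

\begin{thm}\label{th2}
Let $\Phi^1$ and $\Phi^2$ be two solutions, adapted or not, driven by the same
noise. Almost surely on the event $\{\Phi^1_0-\Phi^2_0\in L^1\}$ we have
\[
 \|\Phi^1_t-\Phi^2_t\|_1\le e^{-m^2t}\,\|\Phi^1_0-\Phi^2_0\|_1
 \qquad\text{for every }t\in[0,T]\,.
\]
In particular, two solutions with the same initial datum are indistinguishable.
\end{thm}

\begin{rmk}
Since $T$ is arbitrary, the solution is defined on $[0,\infty)$. For admissible
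data it does not depend on the choice of $\rho$, of $(\delta_j)$, or of the version
of $M$. Indeed, these choices alter $\cG$ and $M$ only on a $\mu$-null set, and the
laws of the $\Phi_t$ do not charge such sets.
\end{rmk}

There are two standard ways to regularize \eqref{eq}. The first keeps the noise and
the gradient structure:
\begin{equation}\label{app1}
 d\Phi^\eps+A\Phi^\eps\,dt+\rho_\eps*\Gamma M^\eps(\Phi^\eps)\,dt
 =\sqrt{4\pi}\,dW\,,\qquad\Phi^\eps_0=\Phi_0\,.
\end{equation}
The second, which is the kind of scheme used to define solutions in
\cite{Gar,HKK1,HKK2,ORW}, smooths the data and keeps the nonlinearity local:
\begin{equation}\label{app2}
 \begin{gathered}
 d\widetilde\Phi^\eps+A\widetilde\Phi^\eps\,dt
 +\int\alpha\,a_{\alpha,\eps}\,
 e^{\alpha\cdot\widetilde\Phi^\eps-|\alpha|^2c_\eps/2}\,\Lambda(d\alpha)\,dt
 =\sqrt{4\pi}\,\rho_\eps*dW\,,\\
 \widetilde\Phi^\eps_0=\rho_\eps*\Phi_0\,.
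 \end{gathered}
\end{equation}

\begin{thm}\label{th3}
Let $\Phi_0$ be admissible, and let $\Phi$ be the corresponding solution. Problems
\eqref{app1} and \eqref{app2} have unique global solutions, and as $\eps\searrow0$
\[
 \sup_{t\le T}\|\Phi^\eps_t-\Phi_t\|_1
 +\sup_{t\le T}\|\widetilde\Phi^\eps_t-\rho_\eps*\Phi_t\|_1\longrightarrow0
 \qquad\text{in probability}\,.
\]
In particular, $\Phi^\eps$ and $\widetilde\Phi^\eps$ converge to $\Phi$ in
probability in $C([0,T];\cH)$.
\end{thm}

Let $\nu$ and $\nu^\eps$ be the probability measures proportional to
$e^{-U/2\pi}\mu$ and to $e^{-U^\eps/2\pi}\mu$, respectively. Both are equivalent to
$\mu$.

\begin{thm}\label{th4}
If $\Phi_0$ has law $\nu$, then the solution is stationary, its law on $[0,T]$ is
invariant under time reversal, and
\begin{equation}\label{gap}
 \big|\operatorname{Cov}\big(\psi_1(\Phi_0),\psi_2(\Phi_t)\big)\big|
 \le e^{-m^2t}\,\|\psi_1\|_{L^2(\nu)}\|\psi_2\|_{L^2(\nu)}
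\end{equation}
for all $\psi_1,\psi_2\in L^2(\nu)$ and $t\ge0$. For every admissible $\Phi_0$, the
law of $\Phi_t$ converges to $\nu$ in total variation as $t\to\infty$.
\end{thm}

\begin{rmk}
The bound $|\alpha|\le2$ is the natural one. If $|\alpha|>2$, the total mass of the
Wick exponential tends to zero in probability (see \cite{RV}). Proposition~\ref{P}
then holds trivially with $M_\alpha=0$. If finitely many such charges are added to
$\Lambda$, the proofs below show that they disappear in the limit.
\end{rmk}

\section{Existence}\label{exist}

We prove Theorem~\ref{th1} by passing to the limit in \eqref{app1}. Throughout, we
write $X_t:=S_t\Phi_0+W_A(t)$ for the solution of the linear equation.

\subsection{The approximated problem}

\begin{lem}\label{reg}
For every initial datum in $\cH$, problem \eqref{app1} has a unique global mild
solution. It is a Borel non-anticipating function of $(\Phi_0,W_A)$, and
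$\Phi^\eps-X\in C([0,T];L^2)$. If $\Phi_0$ has law $\nu^\eps$, then $\Phi^\eps$ is
stationary and reversible, and it satisfies \eqref{gap}, with $\nu^\eps$ in place
of $\nu$, for bounded continuous $\psi_1,\psi_2$.
\end{lem}

\begin{proof}
The map $F:=\rho_\eps*\Gamma M^\eps:\cH\to L^2$ is Lipschitz on bounded sets, so a
unique local solution is given by the contraction principle. Since $\rho$ is even,
$F$ is the $L^2$-gradient of the convex function $U^\eps$. Hence
$(F(\phi+h)-F(\phi),h)_{L^2}\ge0$ for $\phi\in\cH$ and $h\in L^2$. Testing the
equation for $\Phi^\eps-X$ by this same function, we get
$\|\Phi^\eps_t-X_t\|_2\le\int_0^t\|F(X_s)\|_2\,ds$, and the solution is global.

Let $\Pi_\ell$ be the projection on the Fourier modes $|p|\le\ell$, and let
$\Phi^{\eps,\ell}$ solve the same equation with $F_\ell:=\Pi_\ell F(\Pi_\ell\,\cdot)$
in place of $F$. Its low modes form a finite-dimensional gradient diffusion whose
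potential has Hessian at least $m^2$. Its high modes are independent
Ornstein--Uhlenbeck processes with rates at least $m^2$. Thus it is reversible for
the probability measure proportional to $e^{-U^\eps(\Pi_\ell\phi)/2\pi}\mu(d\phi)$,
with spectral gap at least $m^2$ by the Bakry--\'Emery criterion and tensorization
\cite[Ch.~4]{BGL}. For a common initial datum, the monotonicity of $F_\ell$ gives
\[
 \sup_{t\le T}\|\Phi^{\eps,\ell}_t-\Phi^\eps_t\|_2
 \le\int_0^T\|F_\ell(\Phi^\eps_s)-F(\Phi^\eps_s)\|_2\,ds\longrightarrow0
 \qquad\text{as }\ell\to\infty\,.
\]
The weights $e^{-U^\eps(\Pi_\ell\phi)/2\pi}$ converge boundedly to
$e^{-U^\eps(\phi)/2\pi}$. So the laws of the stationary processes converge weakly
on $C([0,T];\cH)$, and the three properties pass to the limit.
\end{proof}

\subsection{A priori estimates}\label{apriori}

Let $\Phi_0$ be admissible, with law $g\mu$. For $K\ge1$ we set
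\[
 \Omega_{\eps,K}:=\{g(\Phi_0)\le K\,,\ U^\eps(\Phi_0)\le K\}\,,\qquad
 \theta_K:=\limsup_{\eps\searrow0}\PP(\Omega_{\eps,K}^c)\,.
\]
Since $|U^\eps-U|\le R_\eps$, Proposition~\ref{P} implies that $\theta_K\to0$ as
$K\to\infty$. The law of $\Phi_0$ restricted to $\Omega_{\eps,K}$ is bounded by
$C_Ke^{-U^\eps/2\pi}\mu$, where $C_K:=Ke^{K/2\pi}$. This last measure is invariant
for \eqref{app1}. Hence, for every Borel $\psi\ge0$ and every $t$,
\begin{equation}\label{dom}
 \E\big[\ind_{\Omega_{\eps,K}}\psi(\Phi^\eps_t)\big]
 \le C_K\int_\cH\psi\,e^{-U^\eps/2\pi}\,d\mu\,.
\end{equation}
In particular, for every Borel set $B\subseteq\cH$,
\begin{equation}\label{est1}
 \PP(\Phi^\eps_t\in B)\le C_K\,\mu(B)+\PP(\Omega_{\eps,K}^c)\,.
\end{equation}
Letting $K\to\infty$ with $\eps$ fixed, we see that the law of $\Phi^\eps_t$ is
absolutely continuous with respect to $\mu$. By Fubini's theorem, almost surely,
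$\Phi^\eps_t\in\cG$ for almost every $t$. Taking instead $B=\{R_\eps>\eta\}$, and
letting first $\eps\searrow0$ and then $K\to\infty$, we obtain
\begin{equation}\label{est2}
 R_\eps(\Phi^\eps_t)\to0\quad\text{in probability for every $t$, hence in measure on }
 \Omega\times(0,T)\,.
\end{equation}
Finally, the function $x^2e^{-x/2\pi}$ is bounded on $[0,\infty)$. So \eqref{dom}
with $\psi=(U^\eps)^2$ and Markov's inequality give
\begin{equation}\label{est3}
 \lim_{\lambda\to\infty}\limsup_{\eps\searrow0}
 \PP\big(\|U^\eps(\Phi^\eps)\|_{L^2(0,T)}>\lambda\big)=0\,.
\end{equation}
We refer to \eqref{est3} by saying that these norms are bounded in probability.
This is the uniform integrability of the drift, and we use it through the following
form of Vitali's theorem.

\begin{lem}\label{vit}
Let $f_\eps\ge0$ tend to $0$ in measure on $\Omega\times(0,T)$, and let
$\|f_\eps\|_{L^2(0,T)}$ be bounded in probability. Then $\int_0^Tf_\eps\,dt\to0$ in
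probability.
\end{lem}

\begin{proof}
For $\eta>0$ we have
$\int_0^Tf_\eps\,dt\le\eta T+|\{t:f_\eps(t)>\eta\}|^{1/2}\|f_\eps\|_{L^2(0,T)}$,
and the last product tends to $0$ in probability.
\end{proof}

\subsection{Passage to the limit as $\eps\searrow0$}\label{limit}

The drift in \eqref{app1} is $\Gamma N^\eps$, where
$N^\eps(t):=\rho_\eps*M^\eps(\Phi^\eps_t)$ is a nonnegative family. It satisfies
\begin{equation}\label{defect}
 \tn{N^\eps(t)}=U^\eps(\Phi^\eps_t)\,,\qquad
 \tn{N^\eps(t)-M(\Phi^\eps_t)}\le R_\eps(\Phi^\eps_t)\,.
\end{equation}
We apply Proposition~\ref{stab} pathwise to $\Phi^\eps$ and $\Phi^{\eps'}$. For
every $\kappa>0$ it gives, almost surely,
\[
 \sup_{t\le T}\|\Phi^\eps_t-\Phi^{\eps'}_t\|_1
 \le4\pi^2\kappa+\int_0^T\min\{2u,\,2v+v^2/\kappa\}\,dt\,,
\]
where $u:=U^\eps(\Phi^\eps)+U^{\eps'}(\Phi^{\eps'})$ and
$v:=R_\eps(\Phi^\eps)+R_{\eps'}(\Phi^{\eps'})$. By \eqref{est2}, \eqref{est3} and
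Lemma~\ref{vit}, the integral tends to $0$ in probability as $\eps,\eps'\searrow0$.
Since $\kappa$ is arbitrary, $\Phi^\eps-X$ is Cauchy in probability in
$C([0,T];L^1)$. Hence there is an adapted process $\Phi$, with paths in
$C([0,T];\cH)$, such that
\begin{equation}\label{conv}
 \sup_{t\le T}\|\Phi^\eps_t-\Phi_t\|_1\to0\qquad\text{in probability}\,.
\end{equation}

Passing to the limit in \eqref{est1}, we obtain
\begin{equation}\label{ac}
 \PP(\Phi_t\in B)\le C_K\,\mu(B)+\theta_K
\end{equation}
for open sets $B$, and then for Borel sets by the outer regularity of $\mu$. Thus
the law of $\Phi_t$ is absolutely continuous with respect to $\mu$, and almost
surely $\Phi_t\in\cG$ for almost every $t$.

We now identify the limit of the drift. For every $t$ and $\delta$,
\eqref{defect} yields
\[
 \tn{N^\eps(t)-M(\Phi_t)}\le R_\eps(\Phi^\eps_t)+R_\delta(\Phi^\eps_t)
 +\tn{M^\delta(\Phi^\eps_t)-M^\delta(\Phi_t)}+R_\delta(\Phi_t)\,.
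\]
As $\eps\searrow0$, the first term on the right tends to $0$ in probability by
\eqref{est2}. So does the third, by \eqref{conv} and the continuity of $M^\delta$
on $\cH$. Therefore, by \eqref{est1} and \eqref{ac},
\[
 \limsup_{\eps\searrow0}\PP\big(\tn{N^\eps(t)-M(\Phi_t)}>4\eta\big)
 \le2C_K\,\mu(R_\delta>\eta)+2\theta_K\,.
\]
Letting $\delta\searrow0$ and then $K\to\infty$, we conclude that
$\tn{N^\eps-M(\Phi)}\to0$ in measure on $\Omega\times(0,T)$.

In particular, $U^\eps(\Phi^\eps)\to U(\Phi)$ almost everywhere along a
subsequence. By Fatou's lemma and \eqref{est3}, $U(\Phi)\in L^2(0,T)$ almost surely.
Since $\tn{N^\eps-M(\Phi)}\le U^\eps(\Phi^\eps)+U(\Phi)$, Lemma~\ref{vit} now shows
that
\[
 \int_0^T\|\Gamma N^\eps(t)-\Gamma M(\Phi_t)\|_\cH\,dt
 \le C\int_0^T\tn{N^\eps(t)-M(\Phi_t)}\,dt\longrightarrow0
 \qquad\text{in probability}\,.
\]
We may thus let $\eps\searrow0$ in the mild form of \eqref{app1}, and we obtain
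\eqref{mild}. Hence $\Phi$ is a solution.

\subsection{Deterministic initial data}\label{det}

We apply the above on the space $(\cH\times\Omega,\mu\otimes\PP)$, with $\Phi_0$
equal to the first coordinate. Along a subsequence, \eqref{conv} holds almost
surely. By Lemma~\ref{reg}, the limit is then a Borel non-anticipating function of
$(\Phi_0,W_A)$, and it satisfies the requirements of Definition~\ref{sol}
$\mu\otimes\PP$-almost everywhere. By Fubini's theorem, for $\mu$-almost every
$\phi$ it is an adapted solution starting from $\phi$. This completes the proof of
Theorem~\ref{th1}. Note that the same function of $(\Phi_0,W_A)$ provides a
solution for every admissible datum.

\section{Continuous dependence on the initial datum}\label{dep}

We prove Theorem~\ref{th2}. Fix $\omega$ such that both paths satisfy the
requirements of Definition~\ref{sol} and $\Phi^1_0-\Phi^2_0\in L^1$. The stochastic
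convolution cancels in the difference of the two equations. So
Proposition~\ref{stab} applies with $N^i:=M(\Phi^i)$,
$u:=U(\Phi^1)+U(\Phi^2)$ and $v:=0$, and it gives
\[
 \|\Phi^1_t-\Phi^2_t\|_1\le e^{-m^2t}\,\|\Phi^1_0-\Phi^2_0\|_1+4\pi^2\kappa
\]
for all $t\in[0,T]$ and $\kappa>0$. It remains to let $\kappa\searrow0$.

\section{Approximation with smooth noise}\label{smooth}

We prove Theorem~\ref{th3}. The statements about $\Phi^\eps$ are Lemma~\ref{reg}
and \eqref{conv}. As for \eqref{app2}, the function
$Y:=\widetilde\Phi^\eps-\rho_\eps*X$ has to solve
\[
 \partial_tY+AY=-\int\alpha\,e^{\alpha\cdot Y}M^\eps_\alpha(X)\,\Lambda(d\alpha)\,,
 \qquad Y_0=0\,.
\]
The coefficients are continuous in time and smooth in space, so there is a unique
maximal classical solution, smooth in space. From
$(\alpha\cdot Y)e^{\alpha\cdot Y}\ge\alpha\cdot Y$ we get
$(\partial_t-\Delta)|Y|^2\le2|Y|\,|\Gamma M^\eps(X)|$. By the maximum principle $Y$
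is bounded, and hence global.

We do not compare $\widetilde\Phi^\eps$ with $\Phi$ directly, but with the solution
of \eqref{app1} for the same $\eps$, for which \eqref{est3} is available. The
processes $\widetilde\Phi^\eps$ and $\rho_\eps*\Phi^\eps$ have the same initial
datum and the same noise. Their difference $Z$ satisfies $Z_0=0$ and
$\partial_tZ+AZ=f$, where
\[
 f=-\int\alpha\,(e^{\alpha\cdot Z}-1)M^\eps_\alpha(\Phi^\eps)\,\Lambda(d\alpha)
 -\Gamma D\,,\qquad
 D:=M^\eps(\Phi^\eps)-\rho_\eps*\rho_\eps*M^\eps(\Phi^\eps)\,.
\]
The family $D$ is the difference of two nonnegative families of norm
$U^\eps(\Phi^\eps)$, and the triangle inequality gives
$\tn D\le2R_\eps(\Phi^\eps)$. By \eqref{sign} and \eqref{dual}, the hypothesis of
Lemma~\ref{chain} holds with $u=2U^\eps(\Phi^\eps)$ and $v=2R_\eps(\Phi^\eps)$.
As in Section~\ref{limit}, we deduce from \eqref{est2}, \eqref{est3} and
Lemma~\ref{vit} that $\sup_{t\le T}\|Z_t\|_1\to0$ in probability. Since
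$\|\rho_\eps*(\Phi^\eps_t-\Phi_t)\|_1\le\|\Phi^\eps_t-\Phi_t\|_1$, the theorem
follows from \eqref{conv}.

\begin{rmk}
The processes $\widetilde\Phi^\eps$ also converge in probability in $C([0,T];\cH)$
for initial data $\Phi_0+h$, where $\Phi_0$ is admissible and $h$ is any
$\mathcal F_0$-measurable random element of $L^1$. Indeed, choose
$\mathcal F_0$-measurable $h_j$, each taking countably many smooth values, with
$\|h-h_j\|_1\le1/j$. By the Cameron--Martin theorem, $\Phi_0+h_j$ is admissible. By
\eqref{sign} and Lemma~\ref{chain} with $u=v=0$, the solutions of \eqref{app2} with
data $\Phi_0+h$ and $\Phi_0+h_j$ stay within distance $1/j$ in $L^1$, for every
$\eps$. The Cauchy property follows.
\end{rmk}

\section{The Gibbs measure}\label{gibbs}

We prove Theorem~\ref{th4}. By Proposition~\ref{P} and bounded convergence, the
densities $g^\eps:=d\nu^\eps/d\mu$ converge to $g:=d\nu/d\mu$ in $L^1(\mu)$. Let
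$\Phi_0$ have law $\mu$. By \eqref{conv}, for every bounded continuous $\psi$ on
$C([0,T];\cH)$,
\[
 \E\big[g^\eps(\Phi_0)\,\psi(\Phi^\eps)\big]\longrightarrow
 \E\big[g(\Phi_0)\,\psi(\Phi)\big]\,.
\]
The left-hand side is the expectation of $\psi$ for the stationary solution of
\eqref{app1}. By Section~\ref{det} and Theorem~\ref{th2}, the right-hand side is
the expectation of $\psi$ for the solution of \eqref{eq} with initial law $\nu$.
Therefore stationarity, invariance under time reversal, and \eqref{gap} for bounded
continuous functions follow from Lemma~\ref{reg}. Inequality \eqref{gap} extends to
$L^2(\nu)$ by density.

An admissible datum has law $\psi_1\nu$ for some probability density $\psi_1$. If
$\psi_1\in L^2(\nu)$, then \eqref{gap} gives, for the corresponding solution,
\[
 \sup_{|\psi_2|\le1}\Big|\E\,\psi_2(\Phi_t)-\int\psi_2\,d\nu\Big|
 \le e^{-m^2t}\,\|\psi_1\|_{L^2(\nu)}\,.
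\]
The general case follows by approximating $\psi_1$ in $L^1(\nu)$ with bounded
densities.

\appendix
\section{A stability inequality}\label{appA}

This appendix is deterministic. For $\kappa>0$ and $z\in\R^n$ we put
\[
 \Psi_\kappa(z):=\sqrt{\kappa^2+|z|^2}-\kappa\,,\qquad
 \nabla\Psi_\kappa(z)=\frac{z}{\sqrt{\kappa^2+|z|^2}}\,.
\]
The vector $\nabla\Psi_\kappa(z)$ is a positive multiple of $z$. Hence
\begin{equation}\label{sign}
 \big(\alpha\cdot\nabla\Psi_\kappa(z)\big)\big(e^{\alpha\cdot z}-1\big)\ge0
 \qquad\text{for all }\alpha,z\in\R^n\,.
\end{equation}
This is the only place where the structure of the nonlinearity is used.

\begin{lem}\label{chain}
Let $Z\in C([0,T];C^2(\T;\R^n))$ and $f\in L^1(0,T;C(\T;\R^n))$ satisfy
$\partial_tZ+AZ=f$. Let $\kappa>0$ and $w:=\nabla\Psi_\kappa(Z)$. Assume that, for
some measurable functions $u,v\ge0$ on $(0,T)$,
\[
 \int_{\T}w\cdot f\le2\min\big\{u,\ v\,(1+\|\nabla w\|_2)\big\}
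 \qquad\text{a.e.\ in }(0,T)\,.
\]
Then, for every $t\in[0,T]$,
\begin{equation}\label{main}
 \|Z_t\|_1\le e^{-m^2t}\|Z_0\|_1+4\pi^2\kappa
 +\int_0^T\min\{2u,\,2v+v^2/\kappa\}\,ds\,.
\end{equation}
\end{lem}

\begin{proof}
By convexity, $z\cdot\nabla\Psi_\kappa(z)\ge\Psi_\kappa(z)$. Moreover
$0\le D^2\Psi_\kappa\le\kappa^{-1}I$, so that
$D^2\Psi_\kappa\,p\cdot p\ge\kappa|D^2\Psi_\kappa\,p|^2$ for all $p\in\R^n$.
Testing the equation by $w$ and integrating by parts, we get
\[
 \frac{d}{dt}\int_{\T}\Psi_\kappa(Z)+m^2\int_{\T}\Psi_\kappa(Z)
 +\kappa\|\nabla w\|_2^2\le\int_{\T}w\cdot f\,.
\]
Since $2v\|\nabla w\|_2\le\kappa\|\nabla w\|_2^2+v^2/\kappa$, the sum of the first
two terms is at most $\min\{2u,2v+v^2/\kappa\}$. We integrate in time and use
$\Psi_\kappa(z)\le|z|\le\Psi_\kappa(z)+\kappa$.
\end{proof}

\begin{prop}\label{stab}
For $i=1,2$, let $\phi^i\in C([0,T];\cH)$ satisfy $\phi^i_t\in\cG$ for almost every
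$t$, and let $N^i(t)$ be nonnegative families, jointly measurable in $(\alpha,t)$.
Let $u\in L^1(0,T)$ and a measurable function $v$ satisfy
\[
 \tn{N^1}+\tn{N^2}\le u\,,\qquad
 \tn{N^1-M(\phi^1)}+\tn{N^2-M(\phi^2)}\le v\qquad\text{a.e.\ in }(0,T)\,.
\]
Assume that $Z:=\phi^1-\phi^2$ satisfies $Z_0\in L^1$ and
\[
 Z_t=S_tZ_0-\int_0^tS_{t-s}\,\Gamma\big(N^1(s)-N^2(s)\big)\,ds
 \qquad\text{for every }t\in[0,T]\,.
\]
Then \eqref{main} holds for every $\kappa>0$ and $t\in[0,T]$.
\end{prop}

\begin{proof}
The semigroup maps finite measures into $L^1$ without increasing the total
variation, so $Z_t\in L^1$ for every $t$. The function $Z^\delta:=\rho_\delta*Z$ is
smooth in space and solves $\partial_tZ^\delta+AZ^\delta=f$, where
\[
 f:=-\Gamma(\rho_\delta*N^1)+\Gamma(\rho_\delta*N^2)\,.
\]
Let $w:=\nabla\Psi_\kappa(Z^\delta)$. The second inequality in \eqref{dual} gives
$\int w\cdot f\le2u$.

To obtain the other bound, we introduce the commutators
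$D^i:=\rho_\delta*N^i-M^\delta(\phi^i)$. Writing
\[
 D^i=\rho_\delta*\big(N^i-M(\phi^i)\big)+\big(\rho_\delta*M(\phi^i)-M(\phi^i)\big)
 +\big(M(\phi^i)-M^\delta(\phi^i)\big)\,,
\]
we see that
$\tn{D^1}+\tn{D^2}\le v_\delta:=v+R_\delta(\phi^1)+R_\delta(\phi^2)$. By
\eqref{chaos} we have the exact identity
$M^\delta_\alpha(\phi^1)=e^{\alpha\cdot Z^\delta}M^\delta_\alpha(\phi^2)$. Hence
\[
 f=-\int\alpha\,\big(e^{\alpha\cdot Z^\delta}-1\big)M^\delta_\alpha(\phi^2)\,
 \Lambda(d\alpha)-\Gamma D^1+\Gamma D^2\,.
\]
By \eqref{sign}, the scalar product of the first term with $w$ is nonpositive. The
first inequality in \eqref{dual} then gives
$\int w\cdot f\le2v_\delta(1+\|\nabla w\|_2)$.

Lemma~\ref{chain} now yields \eqref{main} with $Z^\delta$ and $v_\delta$ in place
of $Z$ and $v$. Take $\delta=\delta_j$ and let $j\to\infty$. We have
$Z^{\delta_j}_t\to Z_t$ in $L^1$ for every $t$, and $v_{\delta_j}\to v$ almost
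everywhere by the definition of $\cG$. The integrand is dominated by $2u$, so the
inequality passes to the limit.
\end{proof}

\section{Convergence of the chaos}\label{appB}

This appendix is devoted to Proposition~\ref{P}. Rhodes and Vargas \cite{RVc}
showed that the critical chaos does not charge polar sets. We need a version of
this property that is uniform along the approximation.

\begin{lem}\label{equi}
Let $0<|\alpha|\le2$. For every $\eta>0$,
\[
 \lim_{\delta\searrow0}\ \sup_{\eps}\
 \mu\big(\|M^\eps_\alpha-\rho_\delta*M^\eps_\alpha\|_*>\eta\big)=0\,.
\]
\end{lem}

The proof discards the points at which the field is too high, and bounds the energy
of the remaining mass. Truncations of this kind, and the reduction to a scale
invariant field, come from \cite{Ber,DRSV1,DRSV2,JSW,Lac}.

\begin{proof}
We write $\gamma:=|\alpha|$, $a:=a_{\alpha,\eps}$ and
$\tau:=\lceil\log(1/\eps)\rceil$, so that $a^2\le\tau$. Constants never depend on
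$\eps$, and $|x-y|$ is the distance on $\T$.

\medskip\noindent\emph{Step 1: a scale decomposition.}
Let $k\in C_c^\infty(\R^2)$ be radial, positive definite and supported in the unit
ball, with $k(0)=1$ and $\int k>0$. Let $(L_s(x))_{s\ge0,\,x\in\T}$ be the
continuous centered Gaussian field with
\[
 \E[L_s(x)L_{s'}(y)]=\int_0^{s\wedge s'}k\big(e^u(x-y)\big)\,du\,.
\]
For each $x$, the process $L_\cdot(x)$ is a standard Brownian motion. For the
planar field with this covariance, $\sup_{s\ge0}\sup_{x}(L_s(x)-2s)$ is almost
surely finite when $x$ ranges over a bounded set \cite[Prop.~19]{DRSV1}. On each
unit square of $\T$, our field has the same law as the planar one. Therefore
\begin{equation}\label{max}
 \Omega_b:=\Big\{\sup_{s\ge0}\sup_{x\in\T}\,(L_s(x)-2s)\le b\Big\}
 \qquad\text{satisfies}\qquad\lim_{b\to\infty}\PP(\Omega_b)=1\,.
\end{equation}

The covariance operator of the distribution $L:=\lim_{s\to\infty}L_s$ has positive
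eigenvalues $\int_0^\infty e^{-2u}\hat k(e^{-u}p)\,du$, $p\in\mathbb Z^2$. For
$p\ne0$ they equal
\[
 |p|^{-2}\int_0^{|p|}u\,\hat k(u)\,du=2\pi|p|^{-2}+O(|p|^{-4})\,.
\]
Those of the scalar free field are $2\pi/(m^2+|p|^2)$. Multiplying the Fourier
coefficients of $L$ by suitable factors $1+O(|p|^{-2})$, we thus obtain a scalar
free field $\varphi$. The Fourier coefficients of $\varphi-L$ have standard
deviation $O(|p|^{-3})$, so $\varphi-L$ is almost surely a bounded function.
Moreover, with $L^\eps:=\rho_\eps*L$, the difference $c_\eps-\E[L^\eps(x)^2]$ is
bounded. We may replace $\alpha\cdot\phi$ by $\gamma\varphi$ in \eqref{chaos}
without changing the law. Then, for an almost surely finite random variable
$\Theta$ that does not depend on $\eps$,
\begin{equation}\label{cmp}
 M^\eps_\alpha(x)\le\Theta\,\mathfrak m(x)\,,\qquad
 \mathfrak m(x):=a\exp\Big(\gamma L^\eps(x)-\frac{\gamma^2}{2}\E[L^\eps(x)^2]\Big)\,.
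\end{equation}

For $x,y\in\T$ define the integer
$r=r(x,y):=\min\{\tau,\lceil\log_+(1/|x-y|)\rceil\}$, with $r=\tau$ if $x=y$. Let
$\chi$ be either $\rho_\eps$ or $\rho_\eps*\rho_\eps$. The quantity
$(\chi*k(e^u\,\cdot))(x-y)$ is bounded by $1$ in absolute value. It equals
$1+O(e^{u-r})$ for $u\le r$, it vanishes for $r+3\le u\le\tau$, and it is
$O(e^{2(\tau-u)})$ for $u\ge\tau$. Integrating in $u$, we find
\begin{equation}\label{cov}
 \big|\E[L_s(x)L^\eps(y)]-s\wedge r\big|\le C_0\quad(0\le s\le\tau)\,,\qquad
 \E[L^\eps(x)L^\eps(y)]\le r+C_0\,.
\end{equation}
Given $b\ge1$ and an integer $J\ge1$, we call a point $x$ \emph{good} if
\begin{align}
 L_s(x)&\le2s+b&&\text{for all }s\in[0,\tau]\,,\label{good1}\\
 L_j(x)&\le2j-j^{1/10}&&\text{for all integers }j\in[J,\tau]\,.\label{good2}
\end{align}

\medskip\noindent\emph{Step 2: the points that are not good carry little mass.}
We claim that, for each $b$,
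\begin{equation}\label{first}
 \lim_{J\to\infty}\ \sup_\eps\
 \E\Big[\ind_{\Omega_b}\int_{\T}\ind_{\{x\text{ not good}\}}\,\mathfrak m(x)\,dx\Big]=0\,.
\end{equation}
On $\Omega_b$, condition \eqref{good1} holds everywhere, so only \eqref{good2} can
fail. Weight the probability by $\mathfrak m(x)/a$. By the Cameron--Martin formula
and \eqref{cov}, $L_s(x)$ then has the law of $B_s+\gamma s+O(1)$ on $[0,\tau]$,
where $B$ is a Brownian motion and the error is deterministic and at most $2C_0$.

If $\gamma<2$, the expectation in \eqref{first} is at most
$4\pi^2\sum_{j\ge J}\PP\big(B_j>(2-\gamma)j-j^{1/10}-2C_0\big)$. This is the tail of
a convergent series.

If $\gamma=2$, put $\beta_s:=b+2C_0-B_s$. The expectation is at most
\[
 4\pi^2\sqrt\tau\sum_{j=J}^{\tau}
 \PP\big(\beta\ge0\text{ on }[0,\tau]\,,\ \beta_j\le C_b\,j^{1/10}\big)\,.
\]
By the reflection principle, the density at $y$ of $\beta_j$ on the event
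$\{\beta\ge0\text{ on }[0,j]\}$ is at most $C_b\,y\,j^{-3/2}$, and
\begin{equation}\label{refl}
 \PP\Big(\max_{s\le t}B_s\le y\Big)\le C\,\frac{1+|y|}{\sqrt{1+t}}
 \qquad(t\ge0,\ y\in\R)\,.
\end{equation}
By the Markov property at time $j$, the $j$-th term of the sum is thus at most
$C_b\,j^{-6/5}(1+\tau-j)^{-1/2}$. After multiplication by $\sqrt\tau$, the terms
with $j\le\tau/2$ add up to at most $C_bJ^{-1/5}$, and the others to at most
$C_b\tau^{-1/5}$. The sum is empty unless $\tau\ge J$, and \eqref{first} follows.

\medskip\noindent\emph{Step 3: two-point estimate on the good points.}
In this step constants may depend on $\gamma$, $b$ and $J$. We claim that
\begin{equation}\label{second}
 q(x,y):=\E\big[\ind_{\{x,y\text{ good}\}}\,\mathfrak m(x)\mathfrak m(y)\big]
 \le\frac{C}{|x-y|^2\,\big(1+\log_+(1/|x-y|)\big)^3}\,.
\end{equation}
By the Cameron--Martin formula and \eqref{cov},
\[
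 q(x,y)\le Ca^2e^{\gamma^2r}\,\widetilde\PP(x,y\text{ good})\,,
\]
where under $\widetilde\PP$, for $s\le\tau$,
\[
 L_s(x)=B_s+\gamma s+\gamma(s\wedge r)+O(1)\,,\qquad
 L_s(y)=B'_s+\gamma s+\gamma(s\wedge r)+O(1)\,.
\]
Here $(B,B')$ has the original law of $(L_\cdot(x),L_\cdot(y))$, and the errors are
deterministic. Set $\xi:=(2-2\gamma)r-B_r$ and $\xi':=(2-2\gamma)r-B'_r$. If $x$
and $y$ are good, then
\begin{equation}\label{xi}
 \xi\ge r^{1/10}-C\,,\qquad\xi'\ge r^{1/10}-C\,.
\end{equation}
This follows from \eqref{good2} if $r\ge J$, and from \eqref{good1} if $r<J$.
Moreover,
\begin{equation}\label{lap}
 e^{\gamma^2r}\,\widetilde\E\,e^{\gamma\xi}=e^{(2\gamma-\gamma^2/2)r}\le e^{2r}\,.
\end{equation}
If $\gamma<2$, then \eqref{xi}, \eqref{lap} and Markov's inequality give
$q\le C\exp(2r-\gamma r^{1/10})$.

If $\gamma=2$, we must also compensate for the factor $a^2\le\tau$. For good $x$
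and $y$, \eqref{good1} implies
\[
 B_s-B_r\le\xi+C\,,\qquad B'_s-B'_r\le\xi'+C\qquad\text{for all }s\in[r,\tau]\,.
\]
If $r<\tau$, then $|x-y|\ge e^{-r}$. So after time $r$ the increments of $B$ and
$B'$ are independent of each other and of the past. By \eqref{refl}, the
conditional probability of the last event, given the paths up to time $r$, is at
most $C(1+|\xi|)(1+|\xi'|)/(1+\tau-r)$. This bound is trivial if $r=\tau$. We have
$\tau\le(1+r)(1+\tau-r)$, and $\xi,\xi'$ have the same law. Hence \eqref{xi} and
the Cauchy--Schwarz inequality give
\[
 q\le C(1+r)\,e^{4r}\,
 \widetilde\E\big[(1+|\xi|)^2\,\ind_{\{\xi\ge r^{1/10}-C\}}\big]\,.
\]
On the event in the indicator, $(1+|\xi|)^2\le Ce^{\xi}\le C\exp(2\xi-r^{1/10})$.
By \eqref{lap}, $q\le C(1+r)\exp(2r-r^{1/10})$.

In both cases $q\le Ce^{2r}(1+r)^{-3}$. This function of $r$ is comparable to an
increasing one, and $r\le1+\log_+(1/|x-y|)$. Hence \eqref{second} holds.

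\medskip\noindent\emph{Step 4: conclusion.}
Write $M^\eps_\alpha=\sigma'+\sigma''$, where $\sigma'$ is the restriction to the
good points. We have $\|\sigma''-\rho_\delta*\sigma''\|_*\le2\sigma''(\T)$. By
\eqref{max}, \eqref{cmp} and \eqref{first}, we can choose first $b$ and then $J$ so
that this exceeds $\eta/2$ with arbitrarily small probability, uniformly in $\eps$.

Let $G$ be the Green function of $-\Delta$ on $\T$ with zero mean, and put
$G_\delta:=G-2\rho_\delta*G+\rho_\delta*\rho_\delta*G$. The measure
$\sigma'-\rho_\delta*\sigma'$ has total mass zero, so the Cauchy--Schwarz
inequality in $\dot H^1$ gives
\[
 \|\sigma'-\rho_\delta*\sigma'\|_*^2
 \le\iint G_\delta(x-y)\,\sigma'(dx)\,\sigma'(dy)\,.
\]
By \eqref{cmp} and \eqref{second},
\[
 \E\Big[\Theta^{-2}\,\|\sigma'-\rho_\delta*\sigma'\|_*^2\Big]
 \le C\int_{\T}\frac{|G_\delta(z)|}{|z|^2\,(1+\log_+(1/|z|))^3}\,dz\,.
\]
The right-hand side does not depend on $\eps$. We have
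$|G_\delta(z)|\le C(1+\log_+(1/|z|))$ uniformly in $\delta$, and $G_\delta(z)\to0$
for $z\ne0$. So the integral tends to $0$ as $\delta\searrow0$ by dominated
convergence, and the lemma is proved.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P}]
Fix $\alpha$. The measures $M^\eps_\alpha$ converge weakly to $M_\alpha$, almost
surely along a subsequence. By Lemma~\ref{equi} and the lower semicontinuity of
$\|\cdot\|_*$, we get $\|M_\alpha-\rho_\delta*M_\alpha\|_*\to0$ in probability as
$\delta\searrow0$. Next,
\[
 \|M^\eps_\alpha-M_\alpha\|_*\le\|M^\eps_\alpha-\rho_\delta*M^\eps_\alpha\|_*
 +\|\rho_\delta*(M^\eps_\alpha-M_\alpha)\|_1+\|\rho_\delta*M_\alpha-M_\alpha\|_*\,.
\]
For fixed $\delta$, the middle term tends to $0$ in probability by weak
convergence. Letting $\eps\searrow0$ and then $\delta\searrow0$, we conclude that
\[
 R_{\alpha,\eps}:=\|M^\eps_\alpha-M_\alpha\|_*+\|\rho_\eps*M_\alpha-M_\alpha\|_*
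 \longrightarrow0\qquad\text{in $\mu$-probability}\,.
\]

It remains to integrate in $\alpha$. If $|\alpha|<2$, then
$R_{\alpha,\eps}\le M^\eps_\alpha(\T)+3M_\alpha(\T)$. This bound converges in
$L^1(\mu)$ and has expectation $16\pi^2$. Hence $\int R_{\alpha,\eps}\,d\mu\to0$,
and by dominated convergence the contribution of $\{|\alpha|<2\}$ to $R_\eps$ tends
to $0$ in $L^1(\mu)$. The contribution of the same set to $U$ has expectation at
most $4\pi^2\Lambda(\R^n)$. By \eqref{hyp}, the remaining charges are finitely
many, and the proof is complete.
\end{proof}

\end{document}
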